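\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}

\begin{document}
\title[Harmonic morphisms and symmetric dualities]{Polynomial harmonic morphisms and symmetric dualities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}
Let $\delta(n)$ be the least dimension of a space carrying an O-system with $n$ members. Using a topological analogue of O-systems (Definition \ref{DD}), we prove that a homogeneous polynomial harmonic morphism $\R^m\to\R^{n+1}$ of degree at least two with an isolated critical point exists if and only if $2\delta(n)$ divides $m$ (Theorem \ref{EN}). In degree two this is Ou's existence theorem. It follows that a non-affine polynomial harmonic morphism $\R^m\to\R^{n+1}$ exists if and only if $m\ge2\delta(n)$ (Theorem \ref{EP}), and that the critical set of a non-constant harmonic morphism $M^m\to N^{n+1}$ between arbitrary Riemannian manifolds has codimension at least $2\delta(n)$ (Theorem \ref{CR}). These bounds are exponential in $n$ and sharp for every $n$.

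\medskip
\noindent Keywords: Harmonic morphisms, Critical sets, Clifford systems, O-systems, $KO$-theory.

\section{Introduction}

A {\bf harmonic morphism} is a map between Riemannian manifolds whose composition with any local harmonic function on the target is harmonic. Fuglede \cite{Fug} and Ishihara \cite{Ish} identified these maps with the harmonic maps that are {\bf horizontally weakly conformal}. For $\varphi:\R^m\to\R^{n+1}$ and $u\in\R^{n+1}$, put $\varphi_u=\langle\varphi,u\rangle$ and $X_u=\nabla\varphi_u$. The two conditions are then $\Delta\varphi_u=0$ and
\begin{equation}\label{hwc}
\langle X_u,X_v\rangle=\lambda^2\langle u,v\rangle\qquad(u,v\in\R^{n+1}),
\end{equation}
where $\lambda\ge0$ is a function on $\R^m$. The lowest-order Taylor term of a non-constant harmonic morphism at a critical point is a homogeneous polynomial solution of these equations, of degree at least two. So the existence problem for such polynomials decides in which dimensions critical points can occur.

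In degree two the problem is solved. Baird \cite{Bai} constructed quadratic harmonic morphisms from Clifford systems, and Ou and Wood \cite{OW} found a normal form. Ou \cite{Ou} then proved that $Q$-nonsingular quadratic harmonic morphisms $\R^m\to\R^{n+1}$ exist exactly when $2\delta(n)$ divides $m$. Here $\delta(n)$ is the number in Table \ref{tab}, written $m(n)$ in \cite{Ou}. It grows like $2^{n/2}$.

Much less is known in higher degree; see \cite{Rie1,Rie2} for recent accounts. Eells and Yiu \cite{EY} classified the polynomial harmonic morphisms that map spheres to spheres. Ababou, Baird and Brossard \cite{ABB} proved that polynomial solutions of \eqref{hwc} are harmonic when $n\ge1$. For $n\ge2$ they also proved that every non-constant harmonic morphism $\R^m\to\R^{n+1}$ is polynomial, with degree $p$ satisfying
\begin{equation}\label{abb}
p\,(n-1)\le m-2.
\end{equation}
This leads to the best general restriction known to us \cite[\S5.7]{BW}: a non-constant harmonic morphism $M^m\to N^{n+1}$ can have a critical point only if $m\ge2n$, with equality only for $n=1,2,4,8$.

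We show that Ou's existence theorem holds with no restriction on the degree (Theorem \ref{EN}), and hence that the exact threshold for critical points is $2\delta(n)$ (Theorems \ref{EP} and \ref{CR}). For targets of dimension $4,6,10,17$, the restriction just quoted gives $m\ge7,11,19,33$. The sharp bounds are $m\ge8,16,32,256$.

In \S2 we reduce to an isolated critical point and show that the Milnor fibre then has Euler characteristic zero when $n\ge2$. This step is modelled on A'Campo's theorem \cite{AC} that the monodromy of a complex singularity has Lefschetz number zero. Together with Adams's theorem on vector fields, it gives the sharp result for $n\equiv0,1,2,4\pmod8$, but misses a factor $2$ otherwise. In \S3 we recover that factor from the symmetry of a family of Spanier--Whitehead dualities. The outcome, Theorem \ref{SD}, is a nonlinear counterpart of the theorem of Adams, Lax and Phillips \cite{ALP} on spaces of invertible symmetric matrices. The existence theorems are proved in \S4. In \S5 we treat general manifolds, and classify the maps in the least possible domain dimension for targets $\R^3,\dots,\R^{10}$.

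\section{Homogeneous harmonic morphisms and rotation flows}

Throughout, $n\ge1$ and $p\ge2$. Let $\delta(n)=2^e$, where $e$ is the number of integers $s$ with $0<s<n$ and $s\equiv0,1,2,4\pmod 8$.

\begin{table}[htb]
\centering
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|c|c|}
\hline $n$&1&2&3&4&5&6&7&8&9&\dots&$n+8$\\
\hline $\delta(n)$&1&2&4&4&8&8&8&8&16&\dots&$16\,\delta(n)$\\ \hline
\end{tabular}
\medskip
\caption{}\label{tab}
\end{table}

An {\bf O-system} \cite{Ou} on $\R^k$ is a tuple of matrices $\tau_1,\dots,\tau_n$ such that $\tau_b=\sum b_i\tau_i$ is orthogonal for every $b\in S^{n-1}$. By the Hurwitz--Radon theorem, one exists if and only if $\delta(n)\mid k$. An O-system yields symmetric matrices $P_0,\dots,P_n$ on $\R^{2k}$ with $P_iP_j+P_jP_i=2\delta_{ij}\mathrm{Id}$, that is, a {\bf Clifford system}. This in turn yields the harmonic morphism
\begin{equation}\label{cliff}
\R^{2k}\to\R^{n+1},\qquad x\mapsto(\langle P_0x,x\rangle,\dots,\langle P_nx,x\rangle),
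\end{equation}
for which $\lambda=2|x|$.

\begin{definition}
Let $H_p(m,n+1)$ be the set of non-zero homogeneous polynomial maps $\R^m\to\R^{n+1}$ of degree $p$ satisfying \eqref{hwc}. Such a map is {\bf nonsingular} if the origin is its only critical point, that is, if $\lambda(x)>0$ for $x\neq0$.
\end{definition}

For $p=2$ this is $Q$-nonsingularity in the sense of \cite{OW,Ou}. The next lemma is the usual dimension reduction for homogeneous maps.

\begin{lemma}\label{red}
If $\varphi\in H_p(m,n+1)$ is not nonsingular, then some $H_q(m',n+1)$ with $q\ge2$ and $m'<m$ contains a nonsingular map.
\end{lemma}

\begin{proof}
Let $x_0\ne0$ be a critical point. Euler's identity gives $\varphi(x_0)=0$. So $\varphi(x_0+y)=\sum_{j\ge q}\Phi_j(y)$, with $\Phi_j$ homogeneous of degree $j$, $\Phi_q\neq0$ and $q\ge2$. The lowest-order terms of \eqref{hwc} show that $\Phi_q\in H_q(m,n+1)$.

Euler's identity also gives $\partial_{x_0}\Phi_{j+1}=(p-j)\Phi_j$, and so $\partial_{x_0}\Phi_q=0$. Hence the restriction of $\Phi_q$ to $x_0^\perp$ lies in $H_q(m-1,n+1)$. Repeat until the map is nonsingular.
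\end{proof}

For the rest of this section let $\varphi\in H_p(m,n+1)$ be nonsingular. Put $S=S^{m-1}$ and, for $u\in S^n$,
\[
f_u=\varphi_u|_S,\qquad F_u=\{x\in S:f_u(x)\ge0\}.
\]
At a critical point $x$ of $f_u$ we have $X_u(x)=pf_u(x)\,x$. Since $X_u(x)\neq0$, zero is a regular value of $f_u$. Thus $F_u$ is a compact manifold with boundary.

Fix $a\in S^n$, and identify $S^{n-1}$ with the unit sphere of $a^\perp$. For $b\in S^{n-1}$ let
\[
W_b=\lambda^{-2}(\varphi_aX_b-\varphi_bX_a).
\]
By Euler's identity $W_b$ is tangent to $S$. By \eqref{hwc}, $d\varphi(W_b)=\varphi_a\,b-\varphi_b\,a$. So the flow $\Psi^b_t$ of $W_b$ on $S$, which we call the {\bf rotation flow}, covers the rotation of $\R^{n+1}$ through the angle $t$ in the plane of $a$ and $b$. In particular
\begin{equation}\label{flow}
f_{u(t)}\circ\Psi^b_t=f_a,\qquad\text{where } u(t)=a\cos t+b\sin t.
\end{equation}

\begin{lemma}\label{circle}
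If $x$ is a critical point of $f_a$, then $t\mapsto\Psi^b_t(x)$ is a great circle traversed with speed $1/p$.
\end{lemma}

\begin{proof}
Put $c=f_a(x)\ne0$ and $x(t)=\Psi^b_t(x)$, and write $u,u'$ for $u(t),u'(t)$. By \eqref{flow}, $x(t)$ is a critical point of $f_u$ with value $c$. Hence, at $x(t)$,
\[
X_u=pc\,x(t),\qquad\lambda^2=p^2c^2.
\]
For $v\perp u$ we get $p\varphi_v=\langle X_v,x(t)\rangle=0$, so $\varphi(x(t))=cu$. Therefore
\[
x'(t)=\frac{X_{u'}(x(t))}{p^2c},\qquad |x'(t)|=\frac1p .
\]
Let $A_v$ be the Hessian of $\varphi_v$. Take the gradient of the identity $|X_{u'}|^2=|X_u|^2$ and use $A_u(x)x=(p-1)X_u(x)$. At $x(t)$ this gives
\[
A_{u'}X_{u'}=A_uX_u=p(p-1)c\,X_u .
\]
Since $u''=-u$, we conclude that
\[
x''(t)=\frac1{p^2c}\Bigl(-X_u+\frac{p-1}{p}X_u\Bigr)=-\frac{x(t)}{p^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{euler}
Let $\varphi\in H_p(m,n+1)$ be nonsingular. Then

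$(i)$ $p$ divides $\chi(F_a)$, and $m$ is even;

$(ii)$ if $n\ge2$, then $\chi(F_a)=0$, the map $X_a/\lambda:S\to S$ has degree $1$, and $p$ is even.
\end{proposition}

\begin{proof}
The diffeomorphism $\mu=\Psi^b_{2\pi}$ preserves $f_a$. Let $\Gamma$ be the time-one map of the gradient flow of $f_a$. It fixes the critical points and strictly increases $f_a$ elsewhere. As a self-map of $F_a$, it is homotopic to the identity.

Suppose that $\Gamma\mu^j(x)=x$. Then $\Gamma$ does not increase $f_a$ at $\mu^j(x)$, so this point is critical and equals $x$. Lemma \ref{circle} now gives $p\mid j$. By the Lefschetz fixed point theorem, the Lefschetz numbers on $F_a$ therefore satisfy
\begin{equation}\label{lef}
\Lambda(\mu^j)=0\qquad\text{whenever }p\nmid j.
\end{equation}

$(i)$ For $z\ne0$, let $\nu(z)$ be the alternating sum of the multiplicities of $z$ as an eigenvalue of $\mu_*$ on the groups $H_i(F_a;\mathbb C)$. Put $\zeta=e^{2\pi i/p}$. By \eqref{lef},
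\[
\sum_z\nu(z)(\zeta z)^j=\sum_z\nu(z)z^j\qquad\text{for all }j\ge1.
\]
Thus $\nu(\zeta z)=\nu(z)$, and $p$ divides $\sum\nu(z)=\chi(F_a)$.

The manifolds $F_a$ and $F_{-a}$ are diffeomorphic by \eqref{flow}. They cover $S$ and meet in their common boundary. If $m$ were odd, this boundary would be odd-dimensional, and $2=\chi(S)=2\chi(F_a)$. This contradicts $p\mid\chi(F_a)$.

$(ii)$ By Ehresmann's theorem, the $F_u$ are the fibres of a bundle over $S^n$. By \eqref{flow}, $\mu$ is its monodromy around a great circle. Since $S^n$ is simply connected, $\mu$ acts trivially on homology. Hence $\chi(F_a)=\Lambda(\mu)=0$.

Khimshiashvili's formula \cite{Khi} for an isolated critical point states that
\[
\deg(\nabla\varphi_a/|\nabla\varphi_a|)=1-\chi(\{f_a\le0\}).
\]
So the degree is $1$. If $p$ were odd, then $X_a(-x)=X_a(x)$. The preimages of a regular value would come in pairs, and the degree would be even.
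\end{proof}

\section{Symmetric dualities and $KO$-theory}

In this section $S^m=\R^m\cup\{\infty\}$, based at $\infty$. Let $C$ be a finite pointed complex. Recall that a pointed map $C\wedge C\to S^m$ is a {\bf duality} if the slant product with the pulled-back generator gives isomorphisms $\tilde H_i(C)\cong\tilde H^{m-i}(C)$; see \cite{Spa}.

\begin{definition}\label{DD}
A {\bf symmetric duality} of type $(m,n)$ on $C$ is a continuous family of dualities $\beta_b:C\wedge C\to S^m$, $b\in S^{n-1}$, such that
\begin{equation}\label{sym}
\beta_{-b}(y,x)=-\beta_b(x,y).
\end{equation}
It is {\bf odd} if the reduced Euler characteristic of $C$ is odd.
\end{definition}

\begin{example}
An O-system on $\R^k$ gives an odd symmetric duality of type $(2k,n)$ on $C=S^k$, namely $\beta_b(x,y)=(x-y,\ \tau_b(x+y))$.
\end{example}

\begin{proposition}\label{dual}
If $n\ge2$, every nonsingular $\varphi\in H_p(m,n+1)$ gives an odd symmetric duality of type $(m,n)$.
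\end{proposition}

\begin{proof}
Choose $\varepsilon>0$ so that $f_a$ has no critical value in $[-\varepsilon,\varepsilon]$. By \eqref{flow}, neither has any $f_b$. The set $Y=\{f_a\ge\varepsilon\}$ is a non-empty deformation retract of $F_a$, so $\chi(Y)=0$.

Let $C$ be the one-point compactification of the cone $\{rx:r\ge0,\ x\in Y\}$. It is the unreduced suspension of $Y$, and has reduced Euler characteristic $1$.

Put $Q_b=\Psi^b_{\pi/2}$. Then $Q_b$ and $Q_{-b}$ map $Y$ diffeomorphically onto the disjoint compact sets $\{f_b\ge\varepsilon\}$ and $\{f_b\le-\varepsilon\}$. Define
\[
\beta_b(rx,sy)=r\,Q_b(x)-s\,Q_{-b}(y).
\]
The angle between $Q_b(x)$ and $Q_{-b}(y)$ is bounded below, uniformly in $b,x,y$. So $\beta$ is proper, and it defines a continuous family $C\wedge C\to S^m$ satisfying \eqref{sym}.

Finally, $\{f_b\le-\varepsilon\}$ is a deformation retract of the complement of $\{f_b\ge\varepsilon\}$ in $S$. The map $\beta_b$ is the suspension of the standard duality map from the join of these two sets to $S$. Its slant product is the Alexander duality isomorphism.
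\end{proof}

To restrict the possible types we use three published results. We write $\xi$ for the tautological line bundle on a real projective space.

\smallskip
\noindent{\bf Fact A} (Adams \cite{Ad1,Ad2}). We have
\[
KO(\RP^{l-1})=\Z[\xi]\big/\bigl(\xi^2-1,\ \delta(l)(\xi-1)\bigr).
\]
The sphere bundle of $m\xi$ over $\RP^{l-1}$ is fibre homotopy trivial only if $\delta(l)\mid m$.

\smallskip
\noindent{\bf Fact B} (Fujii \cite[Theorem 1]{Fuj}). If $l\equiv1\pmod4$, then $KO^1(\RP^l)\cong\Z$.

\smallskip
\noindent{\bf Fact C} (Bott \cite{Bot}; see also \cite{Ad2}). A spin bundle $V$ of rank $8k$ has a $KO$-theory Thom class $U$, and the Adams operation $\psi^3$ satisfies $\psi^3U=\rho(V)U$. Here $\rho(V)$ is associated with the virtual representation of $\mathrm{Spin}(8k)$ with character $\prod_{i=1}^{4k}(1+2\cos\theta_i)$, the $\theta_i$ being the rotation angles.

\smallskip
Let $Z=(S^{n-1}\times S^{n-1})/\{\pm1\}$. Let $s:Z\to Z$ interchange the two factors, and let $T$ be the mapping torus of $s$. It is doubly covered by the mapping torus of the interchange on $S^{n-1}\times S^{n-1}$. The associated line bundle on $T$, and its restriction to the fibre $Z$, are again denoted by $\xi$.

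\begin{lemma}\label{trace}
Suppose that $m$ is even, $n\ge2$, and an odd symmetric duality of type $(m,n)$ exists. Then, for some $j\equiv0\pmod8$, there is a fibrewise pointed map $h$ over $T$ from the fibrewise one-point compactification of
\[
V_1=\R^{m+j}\oplus(m+j)\xi\qquad\text{to that of}\qquad V_2=\R^j\oplus(j+2m)\xi
\]
which has odd degree on each fibre.
\end{lemma}

\begin{proof}
Fix $c\in S^{n-1}$, and let $t$ interchange the factors of $C\wedge C$. Since $S^{n-1}$ is connected and $-1$ has degree one on $S^m$, we have $\beta_ct=-\beta_{-c}\simeq\beta_c$.

Let $\gamma:S^m\to C\wedge C$ be the coevaluation of the duality $\beta_c$. It is a stable map, determined by $\beta_c$ up to homotopy. The coevaluation of $\beta_ct$ is $t\gamma$, with no sign because $m$ is even. Hence $t\gamma\simeq\gamma$ stably. For large $j\equiv0\pmod8$ we can represent $\gamma$ by a map
\[
\gamma:S^{m+j}\to S^j\wedge C\wedge C,\qquad\gamma(z)=(w(z),x(z),y(z)),
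\]
which is homotopic to $(1\wedge t)\gamma$. For $b_1,b_2\in S^{n-1}$, define
\[
h_{b_1,b_2}:S^{m+j}\wedge S^{m+j}\to S^j\wedge S^j\wedge S^m\wedge S^m
\]
by
\[
h_{b_1,b_2}(z_1,z_2)=\bigl(w(z_1),\,w(z_2),\,\beta_{b_1}(x(z_1),x(z_2)),\,\beta_{b_2}(y(z_1),y(z_2))\bigr).
\]

Let $\Z/2$ act on the parameters by $(b_1,b_2)\mapsto(-b_1,-b_2)$ and on the source by interchanging $z_1$ and $z_2$. On the target let it interchange the two copies of $S^j$ and act by $-1$ on each $S^m$. By \eqref{sym}, $h$ is equivariant. These representations give the bundles $V_1$ and $V_2$, so $h$ is a map of the required kind over $Z$.

Now replace $\gamma$ by $(1\wedge t)\gamma$ in the formula, and then interchange the two copies of $S^m$ in the target. The result is $h_{b_2,b_1}$. The first change is realized by an equivariant homotopy, obtained by using the same homotopy of $\gamma$ on both factors. So is the second: the interchange lies in $SO(2m)$, which is connected and commutes with $-1$. Thus the families $h_{b_1,b_2}$ and $h_{b_2,b_1}$ are equivariantly homotopic, and $h$ extends over $T$.

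To find the degree modulo $2$, take a homogeneous basis $(e_i)$ of $\tilde H_*(C;\Z/2)$. The matrix $B$ of the pairing induced by $\beta_b$ is invertible, symmetric and independent of $b$. The class of $\gamma$ is $\sum(B^{-1})_{ik}\,e_i\otimes e_k$. Therefore
\[
\deg h\equiv\sum(B^{-1})_{ik}(B^{-1})_{i'k'}B_{ii'}B_{kk'}\equiv\dim\tilde H_*(C;\Z/2)\equiv1\pmod2.\qedhere
\]
\end{proof}

\begin{lemma}\label{ko}
Let $n\ge3$ be odd, put $\delta=\delta(n)$, and let $I$ be the kernel of the restriction $KO(T)\to KO(Z)$.

$(i)$ In $KO(Z)$, the element $\xi-1$ has order $\delta$, and every torsion element is an integer combination of $1$ and $\xi$.

$(ii)$ There is a homomorphism $\Theta:I\to\Z/2$ such that
\[
\Theta(\xi y)=\Theta(\psi^3y)=\Theta(y)\quad(y\in I),\qquad\Theta\bigl(\delta(\xi-1)\bigr)=1.
\]
\end{lemma}

\begin{proof}
Write points of $\RP^{2n-1}$ as $[v_1,v_2]$ with $v_i\in\R^n$. Put $D_1=\{|v_1|\ge|v_2|\}$ and $D_2=\{|v_1|\le|v_2|\}$. Each $D_i$ deformation retracts onto a copy of $\RP^{n-1}$, and $D_1\cap D_2=Z$. The Mayer--Vietoris sequence is
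\begin{multline*}
KO^{-1}(Z)\xrightarrow{\ \partial\ }KO(\RP^{2n-1})\to KO(D_1)\oplus KO(D_2)\\ \to KO(Z)\to KO^1(\RP^{2n-1}).
\end{multline*}

$(i)$ The last group is torsion-free by Fact B. So torsion in $KO(Z)$ comes from the $D_i$, and Fact A applies. The first projection $Z\to\RP^{n-1}$ has the diagonal as a section, which gives the order of $\xi-1$.

$(ii)$ By Fact A, the image $G$ of $\partial$ is cyclic of order $\delta(2n)/\delta(n)$, generated by $\delta(\xi-1)$. This order is even, because the interval $[n,2n-1]$ contains a power of $2$. Let $\theta$ be the composite $KO^{-1}(Z)\to G\to G/2G=\Z/2$.

The map $s$ extends to an involution of $\RP^{2n-1}$ that fixes $\xi$ and interchanges $D_1$ and $D_2$. So $\partial s^*=-\partial$, and $\theta s^*=\theta$. By the Wang sequence
\[
KO^{-1}(Z)\xrightarrow{1-s^*}KO^{-1}(Z)\xrightarrow{\ \iota\ }KO(T)\to KO(Z),
\]
there is a unique homomorphism $\Theta$ on $I$ with $\Theta\iota=\theta$.

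Both $\iota$ and $\partial$ are induced by collapsing maps onto $\Sigma(Z_+)$, so they commute with $\psi^3$. They also commute with multiplication by $\xi$. On $G$, the operation $\psi^3$ is the identity and $\xi$ acts as $-1$. This proves the first assertion about $\Theta$.

Finally, take an O-system on $\R^\delta$. Since $\tau_{-b}=-\tau_b$, it trivializes $\delta\xi$ over $D_i$ by means of $\tau_{v_i/|v_i|}$. The transition function is
\[
g=\tau_{b_2}\tau_{b_1}^{-1}:Z\to O(\delta).
\]
So $\partial[g]=\pm\delta(\xi-1)$. On $T$, cut along $Z$ and trivialize $\delta\xi$ over $Z\times[0,1]$ by $\tau_{b_1}$. The two ends are then glued by $g^{\pm1}$, so $\iota[g]=\pm\delta(\xi-1)$. Hence $\Theta(\delta(\xi-1))=\theta[g]=1$.
\end{proof}

\begin{theorem}\label{SD}
Let $n\ge3$ be odd and let $4\mid m$. If an odd symmetric duality of type $(m,n)$ exists, then $2\delta(n)\mid m$.
\end{theorem}

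\begin{proof}
Take $h,V_1,V_2$ from Lemma \ref{trace}. Both bundles have rank $2(m+j)\equiv0\pmod8$. In both, the multiplicity of $\xi$ is divisible by $4$, so they are associated with spin representations of $\Z/2$. Evaluating the character in Fact C at the two elements of $\Z/2$ gives
\[
\rho_i:=\rho(V_i)=3^{m+j}+\tfrac12(3^{m+j}-c_i)(\xi-1),
\]
where $c_1=3^{(m+j)/2}$ and $c_2=3^{j/2}$.

Let $2^v$ be the largest power of $2$ dividing $m$. Since $m/2$ is even, the largest power of $2$ dividing $3^{m/2}-1$ is $2^{v+1}$. Hence
\[
\rho_2-\rho_1=\omega\,2^v(\xi-1)\qquad\text{with $\omega$ odd.}
\]
Write $h^*U_2=\kappa U_1$ for the Thom classes. Then $\kappa\in KO(T)$ has odd rank. Applying $\psi^3$ gives $\rho_2\kappa=\rho_1\psi^3\kappa$, that is,
\begin{equation}\label{key}
\rho_1(\psi^3\kappa-\kappa)=\omega\,2^v(\xi-1)\kappa.
\end{equation}

First restrict \eqref{key} to $Z$. There $\xi-1$ is torsion, so $\psi^3\kappa-\kappa$ is torsion. On $KO(Z)\otimes\mathbb Q=\bigoplus_iH^{4i}(Z;\mathbb Q)$, the operation $\psi^3$ acts on the $i$th summand by $9^i$. So $\kappa|_Z$ differs from its rank by a torsion element. By Lemma \ref{ko}$(i)$,
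\[
\kappa=r_0+r_1\xi+y,\qquad r_0,r_1\in\Z,\quad r_0+r_1\text{ odd},\quad y\in I.
\]
Since $\psi^3\xi=\xi$, equation \eqref{key} becomes
\begin{equation}\label{key2}
\rho_1(\psi^3y-y)=\omega(r_0-r_1)\,2^v(\xi-1)+\omega\,2^v(\xi-1)y.
\end{equation}
Restricting to $Z$ once more gives $\delta(n)\mid2^v$.

Suppose that $2^v=\delta(n)$. Then all three terms of \eqref{key2} lie in $I$. By Lemma \ref{ko}$(ii)$, $\Theta$ vanishes on the left side and on the last term, and equals $1$ on the remaining term. This contradiction shows that $2\delta(n)\mid2^v$.
\end{proof}

\section{Existence of polynomial harmonic morphisms}

\begin{theorem}[Existence of nonsingular harmonic morphisms]\label{EN}
Let $m,n\ge1$. A nonsingular homogeneous polynomial harmonic morphism $\R^m\to\R^{n+1}$ of some degree $p\ge2$ exists if and only if $2\delta(n)$ divides $m$. If $n\ge2$, every such map has even degree.
\end{theorem}

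\begin{proof}
If $2\delta(n)\mid m$, then \eqref{cliff} is an example. Conversely, let $\varphi\in H_p(m,n+1)$ be nonsingular. Proposition \ref{euler} settles the case $n=1$ and the assertion on the degree.

Let $n\ge2$. The map
\[
S^n\times S^{m-1}\to S^{m-1},\qquad(u,x)\mapsto X_u(x)/\lambda(x)
\]
is odd in $u$, and has degree $1$ for each $u$ by Proposition \ref{euler}. It therefore induces a fibre map from $\RP^n\times S^{m-1}$ to the sphere bundle of $m\xi$. This is a fibre homotopy equivalence by Dold's theorem \cite{Dol}. By Fact A, $\delta(n+1)\mid m$. In particular $4\mid m$.

If $n\equiv0,1,2,4\pmod8$, then $\delta(n+1)=2\delta(n)$ and we are done.

If $n\equiv3,5,7\pmod 8$, apply Proposition \ref{dual} and Theorem \ref{SD}.

If $n\equiv6\pmod8$, restrict the family of Proposition \ref{dual} to an equator of $S^{n-1}$. This gives an odd symmetric duality of type $(m,n-1)$. Theorem \ref{SD} applies to it, and $\delta(n-1)=\delta(n)$.
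\end{proof}

\begin{theorem}[Existence of non-affine harmonic morphisms]\label{EP}
Let $n\ge1$. A polynomial harmonic morphism $\R^m\to\R^{n+1}$ of degree at least two exists if and only if $m\ge2\delta(n)$. The same holds for polynomial solutions of \eqref{hwc}.
\end{theorem}

\begin{proof}
For existence, compose an orthogonal projection $\R^m\to\R^{2\delta(n)}$ with \eqref{cliff}. Conversely, if a polynomial of degree $p\ge2$ satisfies \eqref{hwc}, then so does its homogeneous part of degree $p$. Lemma \ref{red} yields a nonsingular map on some $\R^{m'}$ with $m'\le m$. Theorem \ref{EN} gives $m'\ge2\delta(n)$.
\end{proof}

Harmonic morphisms $\R^m\to\R^{n+1}$ are polynomial when $n\ge2$ \cite{ABB}. We therefore obtain a Bernstein theorem in its exact range.

\begin{corollary}
Let $n\ge2$ and $m<2\delta(n)$. Every non-constant harmonic morphism $\R^m\to\R^{n+1}$ is an orthogonal projection followed by a similarity. This fails for every $m\ge2\delta(n)$.
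\end{corollary}

In degree two, every harmonic morphism is an orthogonal projection followed by a nonsingular one \cite{OW}. This is false in higher degree.

\begin{example}
Define $\varphi:\mathbb H\times\operatorname{Im}\mathbb H\to\operatorname{Im}\mathbb H$ by $\varphi(q,v)=qv\bar q$. For fixed $v$ it is a multiple of a Hopf map, and for fixed $q$ it is a multiple of a rotation. Hence $\varphi\in H_3(7,3)$, with $\lambda^2=4|q|^2|v|^2+|q|^4$. It is not constant in any fixed direction, its degree is odd, and $7$ is not divisible by $2\delta(2)=4$. So nonsingularity cannot be weakened in Theorem \ref{EN} to dependence on all the variables. The critical set $\{q=0\}$ has codimension exactly $2\delta(2)$.
\end{example}

\section{Properties of critical sets}

Let $\varphi:M^m\to N^{n+1}$ be a non-constant harmonic morphism between connected Riemannian manifolds. We use the following result of Fuglede (see \cite{Fug} and \cite[Chapter 4]{BW}). At each critical point $x$, the map has finite order $p\ge2$. Its Taylor term of degree $p$, called the {\bf symbol} $\hat\varphi_x:T_xM\to T_{\varphi(x)}N$, belongs to $H_p(m,n+1)$.

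\begin{theorem}\label{CR}
If $m<2\delta(n)$, then $\varphi$ is a submersion. If $m\ge2\delta(n)$, its critical set is contained in a countable union of smooth submanifolds of codimension $2\delta(n)$. Both statements are sharp for every $n\ge1$.
\end{theorem}

\begin{proof}
The first statement follows by applying Theorem \ref{EP} to the symbol.

For the second, let $\Sigma_p$ be the set of points of order exactly $p\ge2$, and let $x\in\Sigma_p$. In local coordinates, let $G$ be the map whose components are all the partial derivatives of $\varphi$ of order $p-1$. Then $G$ vanishes on $\Sigma_p$, and
\[
\ker dG_x=L:=\{v\in T_xM:\partial_v\hat\varphi_x\equiv0\}.
\]
The restriction of $\hat\varphi_x$ to $L^\perp$ lies in $H_p(m-\dim L,n+1)$. By Theorem \ref{EP}, $dG_x$ has rank at least $2\delta(n)$.

Choose $2\delta(n)$ components of $G$ with independent differentials at $x$. Near $x$, their common zero set is a submanifold of codimension $2\delta(n)$ containing $\Sigma_p$. Countably many such neighbourhoods cover each $\Sigma_p$.

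Finally, the example in the proof of Theorem \ref{EP} has as its critical set a linear subspace of codimension $2\delta(n)$.
\end{proof}

\begin{corollary}
Let $n\ge2$ and $n+1<m<2\delta(n)$.

$(i)$ If $M$ is closed, then $\varphi$ is the projection of a fibre bundle.

$(ii)$ If $M=S^m$ and $N=S^{n+1}$, with arbitrary metrics, then $(m,n+1)$ is $(7,4)$ or $(15,8)$.
\end{corollary}

\begin{proof}
Part $(i)$ follows from Ehresmann's theorem. In $(ii)$ the fibre is connected, since the base is simply connected. Browder \cite{Bro} proved that if a sphere is the total space of a bundle with connected fibre of positive dimension, over a base other than a point, then the fibre has the homotopy type of $S^d$ with $d\in\{1,3,7\}$. The Gysin sequence gives $d=n$ and $m=2n+1$.
\end{proof}

We turn to the least dimension in which critical points occur. For $n=2,4,8$ the symbols in the next theorem are the Hopf maps, and their classification is known \cite[\S5.7]{BW}.

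\begin{theorem}\label{MIN}
Let $m=2\delta(n)$.

$(i)$ Every critical point of $\varphi$ is isolated, and has even order if $n\ge2$.

$(ii)$ If $2\le n\le9$, the symbol at a critical point is a constant multiple of a map \eqref{cliff} given by an irreducible Clifford system.

$(iii)$ If $2\le n\le9$, every non-affine harmonic morphism $\R^m\to\R^{n+1}$ is such a multiple, up to translations of the domain and the range.
\end{theorem}

\begin{proof}
By Lemma \ref{red} and Theorem \ref{EN}, every element of $H_p(m,n+1)$ is nonsingular, and $p$ is even if $n\ge2$. In particular, at a critical point $x$ of order $p$ there is $c>0$ such that $|d\varphi|\ge c\operatorname{dist}(x,\cdot)^{p-1}$ near $x$. This proves $(i)$.

For $2\le n\le9$, Table \ref{tab} gives $2\delta(n)-2<4(n-1)$. So \eqref{abb} forces $p=2$. By \cite[\S4]{Ou}, every element of $H_2(2\delta(n),n+1)$ is a multiple of a map \eqref{cliff} given by an irreducible Clifford system. This proves $(ii)$.

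In $(iii)$ the map is polynomial by \cite{ABB}, and the preceding argument applies to its top-degree part. Thus
\[
\varphi_u(x)=\langle B_ux,x\rangle+2\langle\ell_u,x\rangle+\varphi_u(0),\qquad B_u^2=c^2|u|^2\,\mathrm{Id},
\]
with $B_u$ symmetric and $c\neq0$. The terms of \eqref{hwc} that are linear in $x$ give $B_u\ell_u=|u|^2w$ for a fixed vector $w$. So $\ell_u=c^{-2}B_uw$, and translation by $c^{-2}w$ removes the linear part.
\end{proof}

\begin{remark}
The results above determine the possible pairs of dimensions, but not the degrees that occur for a given pair. For $n=1$, the maps $z_1^p+\dots+z_k^p$ are nonsingular for every $p$. For $n\ge2$ we know of no nonsingular example of degree greater than two, but we have not proved that none exists. A proof would extend parts $(ii)$ and $(iii)$ of Theorem \ref{MIN} to all $n\ge2$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ABB} R. Ababou, P. Baird and J. Brossard, \emph{Polyn\^omes semi-conformes et morphismes harmoniques}, Math. Z. 231 (1999), 589--604.
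\bibitem{AC} N. A'Campo, \emph{Le nombre de Lefschetz d'une monodromie}, Indag. Math. 35 (1973), 113--118.
\bibitem{Ad1} J. F. Adams, \emph{Vector fields on spheres}, Ann. of Math. 75 (1962), 603--632.
\bibitem{Ad2} J. F. Adams, \emph{On the groups $J(X)$, II}, Topology 3 (1965), 137--171.
\bibitem{ALP} J. F. Adams, P. D. Lax and R. S. Phillips, \emph{On matrices whose real linear combinations are nonsingular}, Proc. Amer. Math. Soc. 16 (1965), 318--322.
\bibitem{Bai} P. Baird, \emph{Harmonic maps with symmetry, harmonic morphisms and deformations of metrics}, Research Notes in Math. 87, Pitman, 1983.
\bibitem{BW} P. Baird and J. C. Wood, \emph{Harmonic morphisms between Riemannian manifolds}, London Math. Soc. Monographs 29, Oxford Univ. Press, 2003.
\bibitem{Bot} R. Bott, \emph{A note on the $KO$-theory of sphere-bundles}, Bull. Amer. Math. Soc. 68 (1962), 395--400.
\bibitem{Bro} W. Browder, \emph{Higher torsion in $H$-spaces}, Trans. Amer. Math. Soc. 108 (1963), 353--375.
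\bibitem{Dol} A. Dold, \emph{Partitions of unity in the theory of fibrations}, Ann. of Math. 78 (1963), 223--255.
\bibitem{EY} J. Eells and P. Yiu, \emph{Polynomial harmonic morphisms between Euclidean spheres}, Proc. Amer. Math. Soc. 123 (1995), 2921--2925.
\bibitem{Fug} B. Fuglede, \emph{Harmonic morphisms between Riemannian manifolds}, Ann. Inst. Fourier 28 (1978), no. 2, 107--144.
\bibitem{Fuj} M. Fujii, \emph{$K_O$-groups of projective spaces}, Osaka J. Math. 4 (1967), 141--149.
\bibitem{Ish} T. Ishihara, \emph{A mapping of Riemannian manifolds which preserves harmonic functions}, J. Math. Kyoto Univ. 19 (1979), 215--229.
\bibitem{Khi} G. M. Khimshiashvili, \emph{On the local degree of a smooth map}, Soobshch. Akad. Nauk Gruz. SSR 85 (1977), 309--311.
\bibitem{Ou} Y.-L. Ou, \emph{Quadratic harmonic morphisms and O-systems}, Ann. Inst. Fourier 47 (1997), 687--713.
\bibitem{OW} Y.-L. Ou and J. C. Wood, \emph{On the classification of quadratic harmonic morphisms between Euclidean spaces}, Algebras Groups Geom. 13 (1996), 41--53.
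\bibitem{Rie1} O. Riedler, \emph{Polynomial harmonic morphisms and eigenfamilies on spheres}, arXiv:2310.19565.
\bibitem{Rie2} O. Riedler, \emph{Harmonic morphisms and minimal submanifolds}, arXiv:2603.01995.
\bibitem{Spa} E. H. Spanier, \emph{Function spaces and duality}, Ann. of Math. 70 (1959), 338--378.
\end{thebibliography}

\end{document}
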